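\documentclass[12pt]{article}
\usepackage{amsthm,amssymb,amsmath,amsfonts,times,hyperref}
\usepackage[a4paper,margin=2.5cm]{geometry}

\def\RR{\mathbb R}
\def\EE{\mathbb E}
\def\PP{\mathbb P}
\def\eps{\varepsilon}
\def\GG{\mathcal G}
\def\Stab{\mathrm{Stab}}
\def\INF{\mathrm{Inf}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title{Noise correlation on product spaces via bounded Gaussian models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a function with small influences, from a finite product space into a convex set, has a model in Gaussian space with the same range, the same mean, and nearly the same Fourier coefficients up to logarithmic degree. Consequently, the reduction of noise correlation problems to Gaussian space holds with an error which is polynomial, rather than logarithmic, in the maximal influence $\tau$. This applies to any number of functions, outcomes and constraints, and requires no knowledge of the Gaussian optimizers. For two-query tests with correlation at most $\rho\in[\frac12,1)$, over an alphabet whose smallest atom is $\alpha$, we prove that the worst-case error is $\tau^{\Theta((1-\rho)/\log(1/\alpha))}$. The model is obtained by convex duality, and the matching lower bound comes from a sparse tribes function.
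\end{abstract}

\section{Introduction}

Let $(\Omega,\mu)$ be a finite probability space whose atoms have mass at least $\alpha\in(0,\frac12]$, and fix an orthonormal basis $\chi_0=1,\chi_1,\dots,\chi_m$ of $L^2(\mu)$. A function $f:\Omega^n\to\RR^q$ has the expansion
$$
f(x)=\sum_{\sigma\in\{0,\dots,m\}^n}\hat f(\sigma)\prod_{i=1}^n\chi_{\sigma_i}(x_i).
$$
The degree $|\sigma|$ of a term is the number of nonzero entries of $\sigma$. We write $f^{=\ell}$ and $f^{\le d}$ for the corresponding parts of the expansion. The noise operator, the noise stability and the low-degree influences are
$$
T_\rho f=\sum_\ell\rho^\ell f^{=\ell},\qquad
\Stab_\rho(f)=\sum_\ell\rho^\ell\|f^{=\ell}\|_2^2,\qquad
\INF_i^{\le d}(f)=\sum_{\sigma_i\ne0,\ |\sigma|\le d}|\hat f(\sigma)|^2 .
$$
The influence $\INF_i(f)$ is the last sum with no restriction on $|\sigma|$. For functions of a standard Gaussian vector we define $F^{\le d}$, $T_\rho F$ and $\Stab_\rho(F)$ in the same way, using the Hermite expansion. In both settings $T_\rho$ is a Markov operator for $\rho\in[0,1]$.

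Borell \cite{Borell} proved that, for $\rho\in[0,1]$, a Gaussian function $F$ with values in $[0,1]$ satisfies $\Stab_\rho(F)\le\Lambda_\rho(\EE F)$. Here $\Lambda_\rho(a)$ is the stability of a half-space of measure $a$. Mossel, O'Donnell and Oleszkiewicz carried this bound over to the hypercube.

\begin{theorem}[Majority is stablest, \cite{MOO}]\label{thm:moo}
Let $\rho\in[0,1)$, and let $f:\{-1,1\}^n\to[0,1]$ have all influences at most $\tau$. Then, as $\tau\to0$,
$$
\Stab_\rho(f)\le\Lambda_\rho(\EE f)+O_\rho\left(\frac{\log\log(1/\tau)}{\log(1/\tau)}\right).
$$
\end{theorem}

The tool behind this theorem, the invariance principle, has a much wider scope. It applies to general Markov operators \cite{DMR}, to products of several functions \cite{Mossel}, to elections with many candidates \cite{IM}, and to the dictatorship tests associated with arbitrary constraint satisfaction problems \cite{Rag}. In each case a discrete problem is reduced to a Gaussian one, and an error $\eps$ is achieved only when $\tau$ is exponentially small in $1/\eps$.

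Eldan, Mikulincer and Raghavendra \cite{EMR} improved the error in Theorem \ref{thm:moo}, for Boolean functions, to $O_\rho(\tau^{(1-\rho)/27})$. They asked whether their method extends to the generalizations of that theorem. Their proof compares two real martingales, and uses the fact that half-spaces are extremal for every value of the mean. Most Gaussian problems have no such family of extremizers. For partitions into three parts, for instance, the natural candidates fail to be optimal once the measures are unequal \cite{HMN}.

\subsection*{Bounded Gaussian models}

In this paper we show that the polynomial rate is a property of the reduction itself. We have two main results.
\begin{itemize}
\item Each low-influence function can be replaced by a single Gaussian function with the same range. The replacement changes the value of every noisy test by at most a power of $\tau$.
\item For two-query tests the exponent which we obtain is optimal up to an absolute factor, in its dependence on both the noise and the alphabet.
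\end{itemize}

\subsubsection*{Multilinear extensions and the classical argument}

Let $G=(G_{i,a})_{i\le n,\,a\le m}$ be a standard Gaussian vector and put $G_{i,0}=1$. The multilinear extension of $f$ is
$$
\GG f=\sum_\sigma\hat f(\sigma)\prod_{i=1}^nG_{i,\sigma_i}.
$$
The map $\GG$ is an isometry and preserves degrees, but it does not preserve boundedness. The classical remedy is to apply $T_{1-\eps}$, show that $\GG T_{1-\eps}f$ is within $\tau^{c\eps}$ of the range of $f$, and truncate. The added noise costs about $\eps$, and balancing $\eps$ against $\tau^{c\eps}$ produces the logarithmic rate.

We add no noise, and look instead for a bounded function whose low-degree part is close to that of $\GG f$. This is a convex feasibility problem. Its dual concerns polynomials of low degree only, and for those the invariance principle is efficient.

\subsubsection*{Our results}

\begin{theorem}[Bounded models]\label{thm:model}
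Let $K$ be a compact convex subset of the unit ball of $\RR^q$. Suppose that $f:\Omega^n\to K$ satisfies $\INF_i^{\le d}(f)\le\tau$ for all $i$, where $d\ge0$ is an integer and $\tau>0$. Then there is a measurable $F:\RR^{mn}\to K$ such that
$$
\EE F=\EE f\qquad\text{and}\qquad
\|F^{\le d}-\GG f^{\le d}\|_2\le4q^{1/3}\alpha^{-2d}\tau^{1/8}.
$$
\end{theorem}

Throughout the paper logarithms are natural, and for $\tau\in(0,1]$ we set
$$
\gamma=\frac1{32\log(1/\alpha)},\qquad d(\tau)=\lfloor\gamma\log(1/\tau)\rfloor .
$$
Call $f$ \emph{$\tau$-regular} if $\INF_i^{\le d(\tau)}(f)\le\tau$ for all $i$. This holds in particular when all influences are at most $\tau$. A \emph{model} of a $\tau$-regular function is a function $F$ given by Theorem \ref{thm:model} with $d=d(\tau)$. One model serves all correlations.

\begin{corollary}\label{cor:stab}
If $f:\Omega^n\to K$ is $\tau$-regular and $F$ is a model of $f$, then for all $\rho\in(-1,1)$,
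$$
|\Stab_\rho(f)-\Stab_\rho(F)|\le10\,q^{1/3}\,\tau^{\gamma(1-|\rho|)}.
$$
\end{corollary}

For $K=[0,1]$, Borell's inequality now gives Theorem \ref{thm:moo} with error $10\tau^{(1-\rho)/23}$. When $K$ is the probability simplex $\Delta_q$, we find that any Gaussian bound on the stability of partitions, upper or lower, holds for low-influence voting rules with a polynomial error. When $K$ is a ball, the same is true of vector-valued Borell inequalities. Both remarks apply to the recent results of Heilman \cite{Heilman} for three candidates and for sphere-valued functions.

Next, let $\nu$ be a probability measure on $\Omega_1\times\dots\times\Omega_k$ whose marginals have atoms of mass at least $\alpha$. As in \cite{Mossel}, let $\rho(\nu)$ be the largest correlation between a function of one of the $k$ coordinates and a function of the remaining ones. Let $(x^{(1)},\dots,x^{(k)})$ have law $\nu^n$. Let $(G^{(1)},\dots,G^{(k)})$ be the Gaussian vectors with the same covariance structure, defined in Section \ref{sec:constructions}.

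\begin{theorem}[Several functions]\label{thm:main}
Suppose that $\rho(\nu)\le\rho<1$. For $j\le k$, let $f_j:\Omega_j^n\to\Delta_q$ be $\tau$-regular and let $F_j$ be a model of $f_j$. Then for all labels $a_1,\dots,a_k\in[q]$,
$$
\left|\EE\prod_{j=1}^kf_{j,a_j}(x^{(j)})-\EE\prod_{j=1}^kF_{j,a_j}(G^{(j)})\right|
\le3k\,7^kq^{1/6}\,\tau^{\gamma(1-\rho)/(800k^2)}.
$$
\end{theorem}

The model $F_j$ depends only on $f_j$ and on its own marginal. Theorem \ref{thm:main} can therefore be averaged over any family of constraints which share their functions, with payoffs of either sign. Thus, \emph{for every $k$-query test whose query distributions satisfy these hypotheses, the soundness against regular functions exceeds the Gaussian soundness by at most a power of $\tau$.} For fixed $k$ and $q$, an error $\eps\le\frac12$ is achieved with $\tau=\eps^{O(\log(1/\alpha)/(1-\rho))}$. The corresponding requirement in \cite{Mossel} has an extra factor $\eps^{-1}\log(1/\eps)$ in the exponent. If the queries are perturbed by independent noise, as in \cite{Rag}, the exponent does not depend on $k$ (Proposition \ref{prop:noisy}).

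Our last result shows that the factor $\gamma(1-\rho)$ cannot be avoided.

\begin{theorem}[Optimality]\label{thm:lower}
Suppose that $\mu$ has an atom of mass exactly $\alpha$, and let $\rho\in[\frac12,1)$. For every sufficiently small $\tau$, there are a function $f:\Omega^n\to\{0,1\}$, for some $n$, with all influences at most $\tau$, and a signed measure $\lambda$ on $[0,\rho]$ of total variation $1$, such that
$$
\int\Stab_r(f)\,d\lambda(r)\ \ge\ \sup_F\int\Stab_r(F)\,d\lambda(r)+\tau^{768\,\gamma(1-\rho)}.
$$
The supremum is over all $[0,1]$-valued functions on Gaussian spaces of any dimension.
\end{theorem}

The measure $\lambda$ describes a two-query test: draw $r$ from $|\lambda|$, query two $r$-correlated points, and pay the product of the answers with the sign of $\lambda$. Hence Theorems \ref{thm:main} and \ref{thm:lower} determine the worst-case exponent for such tests up to an absolute factor. The test depends on $\tau$, so individual problems may have better rates. We do not claim that the dependence on $k$ is optimal, and we do not treat non-product spaces such as the slice \cite{FKMW}.

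\paragraph{Related work.}
Lemma \ref{lem:replace} below is the Lindeberg argument of \cite{MOO,Mossel}. Within Gaussian space, De, Mossel and Neeman \cite{DMN} used boosting to build bounded functions with a prescribed low-degree spectrum. Duality between moment matching and polynomial inequalities is familiar in learning theory \cite{KM,DKPZ}; here we use it to pass between two different spaces. The related question of how many samples are needed in non-interactive simulation is studied in \cite{DMN,GKR}, and Wang \cite{Wang} recently obtained polynomial bounds for it. The rotation argument in Section \ref{sec:lower} is due to Kindler and O'Donnell \cite{KO}. Lemma \ref{lem:propagate} is a form of the classical two-constants theorem.

\section{Gaussian constructions}\label{sec:constructions}

Fix a basis $(\chi^{(j)}_a)_a$ as above for each marginal of $\nu$. For each $i\le n$ independently, let $(G^{(j)}_{i,a})_{j,\,a\ge1}$ be a centered Gaussian vector with the same covariance as $(\chi^{(j)}_a(x^{(j)}_i))_{j,\,a\ge1}$. Each $G^{(j)}$ is then a standard Gaussian vector.

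We will work with functions of both discrete and Gaussian variables. The degree of a basis element is then the sum of its discrete degree and its Hermite degree.

\begin{fact}\label{fact:hyper}
Let $g$ be a real function of degree at most $d$ of independent variables, each of which is either standard Gaussian or discrete with atoms of mass at least $\alpha$. Then $\|g\|_3\le\alpha^{-d}\|g\|_2$.
\end{fact}

Indeed, for each such variable $T_\theta$ is a contraction from $L^2$ to $L^3$ when $\theta\le\alpha^{1/6}/\sqrt2$; see \cite[Chapters 10 and 11]{OD}. This property tensorizes, and $\theta=\alpha$ is allowed because $\alpha\le\frac12$. The same bound holds for a vector each of whose components satisfies it, since $\|\sum_jg_j^2\|_{3/2}\le\sum_j\|g_j\|_3^2$.

The following two lemmas are proven in Section \ref{sec:aux}. For a function $R(z_1,\dots,z_n)$, write $D_iR=R-R|_{z_i=0}$.

\begin{lemma}[Replacement]\label{lem:replace}
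Let $Z_1,\dots,Z_n,Z_1',\dots,Z_n'$ be independent centered random vectors with $\mathrm{Cov}(Z_i)=\mathrm{Cov}(Z_i')$. Let $R$ take values in $\RR^q$ and be affine in each of its $n$ vector arguments. Suppose that $\|D_iR(W)\|_3\le B\|D_iR(W)\|_2$ for all $i$ and all hybrids $W=(Z_1,\dots,Z_l,Z'_{l+1},\dots,Z'_n)$. Put $t_i=\|D_iR(Z)\|_2^2$. Then for every $1$-Lipschitz $h:\RR^q\to\RR$,
$$
|\EE h(R(Z))-\EE h(R(Z'))|\le3Bq^{1/3}\Big(\sum_it_i^{3/2}\Big)^{1/3}.
$$
\end{lemma}

\begin{lemma}[Propagation of smallness]\label{lem:propagate}
Let $\psi$ be analytic in the unit disc, with $|\psi|\le2$ there and $|\psi|\le\eta$ on $[-\frac12,0]$, where $\eta>0$. If $|\zeta|\le\delta\le\frac1{64}$, then $|\psi(\zeta)|\le7\eta^{1-5\sqrt\delta}$.
\end{lemma}

Finally, for $d=d(\tau)$ and $\eps\in[0,1]$, our choice of parameters gives
\begin{equation}\label{eq:params}
\alpha^{-2d}\le\tau^{-1/16},\qquad(1-\eps)^{d+1}\le\tau^{\gamma\eps},\qquad\gamma<\tfrac1{16}.
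\end{equation}
In particular, a model satisfies
\begin{equation}\label{eq:model}
\|F^{\le d}-\GG f^{\le d}\|_2\le4q^{1/3}\tau^{1/16}.
\end{equation}

\section{Existence of bounded models}

Here we prove Theorem \ref{thm:model}. If $d=0$ the constant function $F=\EE f$ works, so assume $d\ge1$. Set $\eps_0=4q^{1/3}\alpha^{-2d}\tau^{1/8}$. Let $h(y)=\max_{v\in K}\langle y,v\rangle$ be the support function of $K$, which is convex and $1$-Lipschitz. Let $\mathcal P_d$ be the space of $\RR^q$-valued polynomials in $G$ of degree at most $d$, with the $L^2$ inner product.

\paragraph{The dual inequality.}
The next proposition says that no polynomial can certify that a model fails to exist. The polynomial in it need not be multilinear and may have large influences.

\begin{proposition}\label{prop:dual}
For every $P\in\mathcal P_d$,
$$
\langle P,\GG f\rangle\le\EE h(P(G))+\eps_0\|P-\EE P\|_2 .
$$
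\end{proposition}

\begin{proof}
If $P$ is constant, the claim holds because $\EE f\in K$. By homogeneity we may therefore assume that $\|P-\EE P\|_2=1$. Let $(H_\beta)$ be the orthonormal Hermite basis on $\RR^m$, so that $H_0=1$ and $H_{e_a}(g)=g_a$. With $G_i=(G_{i,a})_{1\le a\le m}$, write
$$
P=\sum_{|\beta_1|+\dots+|\beta_n|\le d}c_{\beta}\prod_{i=1}^nH_{\beta_i}(G_i),
\qquad s_i=\sum_{\beta:\,\beta_i\ne0}|c_\beta|^2 .
$$
Then $\sum_is_i\le d$.

We first remove the influential variables of $P$. Put $t=\tau^{3/4}$ and $L=\{i:s_i>t\}$, so that $|L|\le d/t$. Let $P'$ be obtained from $P$ by integrating out $G_i$ for all $i\in L$. By Jensen's inequality,
\begin{equation}\label{eq:jensen}
\EE h(P'(G))\le\EE h(P(G)).
\end{equation}
The difference $P-P'$ has norm at most $1$. All of its terms have degree at most $d$ and involve an index in $L$. Hence
\begin{equation}\label{eq:heavy}
\langle P-P',\GG f\rangle\le\Big(\sum_{i\in L}\INF_i^{\le d}(f)\Big)^{1/2}\le\sqrt{d\tau/t}=\sqrt d\,\tau^{1/8}.
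\end{equation}

We now move $P'$ to the discrete space. Let $Z_i'=(H_\beta(G_i))_{1\le|\beta|\le d}$. Then $P'=R(Z_1',\dots,Z_n')$, where $R$ is affine in each argument. Define $Z_i$ by
$$
Z_{i,e_a}=\chi_a(x_i),\qquad Z_{i,\beta}=\xi_{i,\beta}\quad\text{for }2\le|\beta|\le d,
$$
where $x\sim\mu^n$ and the $\xi_{i,\beta}$ are new independent standard Gaussians. Both $Z_i$ and $Z_i'$ are centered with identity covariance. On each hybrid, $D_iR$ has degree at most $d$ in the variables $x,\xi,G$, so Fact \ref{fact:hyper} allows $B=\alpha^{-d}$ in Lemma \ref{lem:replace}. Moreover $t_i\le\min(s_i,t)$, and so $\sum_it_i^{3/2}\le d\sqrt t$. The lemma gives
\begin{equation}\label{eq:swap}
\EE h(R(Z))\le\EE h(P'(G))+3\alpha^{-d}(qd)^{1/3}\tau^{1/8}.
\end{equation}

Consider a term of $R$ in which some $|\beta_i|\ge2$. Evaluated at $Z'$ it is orthogonal to $\GG f$, and evaluated at $Z$ it is orthogonal to $f(x)$. Each of the remaining terms picks out the same Fourier coefficient of $f$ in both cases. Since $f$ takes values in $K$,
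\begin{equation}\label{eq:bounded}
\langle P',\GG f\rangle=\EE\langle R(Z),f(x)\rangle\le\EE h(R(Z)).
\end{equation}
Combine \eqref{eq:jensen}--\eqref{eq:bounded} and use $\sqrt d\le2^d\le\alpha^{-d}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:model}]
Consider the following two subsets of the finite-dimensional space $\mathcal P_d$:
\begin{align*}
\mathcal K&=\{F^{\le d}:\ F:\RR^{mn}\to K\text{ measurable}\},\\
\mathcal B&=\{\GG f^{\le d}+Q:\ Q\in\mathcal P_d,\ \EE Q=0,\ \|Q\|_2\le\eps_0\}.
\end{align*}
The $K$-valued functions form a closed, bounded, convex subset of $L^2$, which is weakly compact. Thus $\mathcal K$ is compact and convex, as is $\mathcal B$. We need to show that they intersect. If they do not, some $P\in\mathcal P_d$ separates them strictly:
$$
\sup_{F:\RR^{mn}\to K}\langle P,F\rangle<\min_{Q'\in\mathcal B}\langle P,Q'\rangle=\langle P,\GG f\rangle-\eps_0\|P-\EE P\|_2 .
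$$
Optimizing $F$ pointwise shows that the left-hand side equals $\EE h(P(G))$. This contradicts Proposition \ref{prop:dual}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:stab}]
Both $f$ and $F$ have norm at most $1$. By \eqref{eq:model}, the contributions of degrees at most $d=d(\tau)$ to the two stabilities differ by at most $8q^{1/3}\tau^{1/16}$. The higher degrees contribute at most $|\rho|^{d+1}$ to each in absolute value. Now apply \eqref{eq:params}.
\end{proof}

\section{Noise correlation of several functions}

This section is devoted to Theorem \ref{thm:main}. Write $g_j=f_{j,a_j}$ and $\Gamma_j=F_{j,a_j}$, both of which take values in $[0,1]$. For $z\in[0,1]^k$ define
$$
E(z)=\EE\prod_{j=1}^kT_{z_j}g_j(x^{(j)})-\EE\prod_{j=1}^kT_{z_j}\Gamma_j(G^{(j)}).
$$
We have $|E|\le1$, and our goal is to bound $E(1,\dots,1)$. We first show that $E$ is polynomially small away from this corner. The two products may each change substantially on the way to the corner, but analyticity will force their difference to remain small.

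\subsection*{Noisy functions}

\begin{proposition}\label{prop:noisy}
Let $\eps\in(0,1]$. With no assumption on $\rho(\nu)$, for all $z\in[0,1-\eps]^k$,
$$
|E(z)|\le9k^2q^{1/3}\tau^{\gamma\eps}.
$$
\end{proposition}

\begin{proof}
For $y\in\RR^k$, let $\pi(y)$ be the product of the coordinates of $y$ after each is truncated to $[0,1]$. Then $|\pi(y)-\pi(y')|\le\sum_j|y_j-y_j'|$, so $\pi$ is $\sqrt k$-Lipschitz. Let $d=d(\tau)$, and compare the expectations of $\pi$ at the five vectors
$$
(T_{z_j}g_j)_j,\quad(T_{z_j}g_j^{\le d})_j,\quad(\GG T_{z_j}g_j^{\le d})_j,\quad(T_{z_j}\Gamma_j^{\le d})_j,\quad(T_{z_j}\Gamma_j)_j .
$$
The $j$-th entry is evaluated at $x^{(j)}$ in the first two vectors and at $G^{(j)}$ in the others. The difference between the two extreme expectations is $E(z)$.

The first and last steps cost at most $k(1-\eps)^{d+1}$ each. By \eqref{eq:model}, the third costs at most $4kq^{1/3}\tau^{1/16}$. For the second step, use Lemma \ref{lem:replace} with
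$$
Z_i=(\chi^{(j)}_a(x_i^{(j)}))_{j,\,a\ge1},\qquad Z_i'=(G^{(j)}_{i,a})_{j,\,a\ge1}.
$$
The $j$-th component of the polynomial involves only the variables with superscript $j$. Fact \ref{fact:hyper}, applied to each component, therefore allows $B=\alpha^{-d}$. Since $t_i\le k\tau$ and $\sum_it_i\le kd$, this step costs at most
$$
3\sqrt k\,\alpha^{-d}k^{1/3}\big(kd\sqrt{k\tau}\big)^{1/3}\le3k^{4/3}\alpha^{-2d}\tau^{1/6}.
$$
Add the four errors and apply \eqref{eq:params}.
\end{proof}

\subsection*{Analytic continuation}

\begin{lemma}\label{lem:analytic}
Suppose that $\rho(\nu)\le\rho$ with $\rho\in(0,1)$. Fix $j$, and fix $z_l\in[0,1]$ for all $l\ne j$. Then $z_j\mapsto E(z)$ extends analytically to the disc $|z_j|<1/\rho$, where it is bounded by $2$.
\end{lemma}

\begin{proof}
We show that each of the two terms of $E$ extends to a function bounded by $1$. Let $u\in[0,1]$ be the product of the factors with $l\ne j$. Let $M$ be the conditional expectation given the variables with superscript $l\ne j$. We claim that $M$ maps functions of pure degree $\ell$ in the $j$-th variables to functions of pure degree $\ell$, and has norm at most $\rho^\ell$ on them.

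In the discrete case we view the remaining variables as a point of the product space $(\prod_{l\ne j}\Omega_l)^n$. Then $M$ is the $n$-th tensor power of an operator which fixes constants, preserves means, and has norm at most $\rho$ on centered functions. The claim follows.

In the Gaussian case, the remaining variables span the same linear space as some standard Gaussian vector $G'$. The covariance matrix between $G^{(j)}$ and $G'$ has norm at most $\rho$. This is because it is block diagonal in $i$, and linear combinations of the $\chi_a^{(l)}$ with $l\neq j$ are functions of the remaining coordinates of $\nu$. By the singular value decomposition, after rotating both vectors they split into independent pairs with correlations $\rho_s\le\rho$, together with unpaired coordinates, for which we put $\rho_s=0$. Then $MH_\beta=\prod_s\rho_s^{\beta_s}\,H_\beta$, and the claim follows again.

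In either case, writing $g$ for $g_j$ or $\Gamma_j$, the term in question equals $\sum_\ell z_j^\ell\langle Mg^{=\ell},u^{=\ell}\rangle$. Its coefficients satisfy
$$
\sum_\ell\rho^{-\ell}|\langle Mg^{=\ell},u^{=\ell}\rangle|\le\sum_\ell\|g^{=\ell}\|_2\|u^{=\ell}\|_2\le1.\qedhere
$$
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Replacing $\rho$ by $\max(\rho,\frac34)$ decreases $1-\rho$ by a factor of at most $4$. It is therefore enough to prove the bound for $\rho\ge\frac34$, with $200$ in place of $800$. Set
$$
\delta=\frac1{100k^2},\qquad\eps=(1-\rho)\delta,\qquad\eta_0=9k^2q^{1/3}\tau^{\gamma\eps},\qquad\eta_j=7\eta_{j-1}^{1-1/(2k)}.
$$
We may assume that $\eta_0\le1$, since otherwise the bound is trivial. We show by induction on $j$ that
\begin{equation}\label{eq:induction}
|E|\le\eta_j\quad\text{on }[0,1]^j\times[0,1-\eps]^{k-j}.
\end{equation}
The case $j=0$ is Proposition \ref{prop:noisy}. For the inductive step, fix all variables other than $z_j$ in their ranges. Put $b=\rho(1-\eps)\ge\frac12$ and substitute
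$$
z_j=\frac1\rho\cdot\frac{\zeta+b}{1+b\zeta}.
$$
This maps the unit disc onto the disc of Lemma \ref{lem:analytic}. It maps $[-\frac12,0]$ into $[0,1-\eps]$, where $|E|\le\eta_{j-1}$. The interval $[1-\eps,1]$ is the image of $[0,\zeta_1]$, where
$$
\zeta_1=\frac{\rho-b}{1-b\rho}\le\frac{\eps}{1-\rho}=\delta .
$$
Since $5\sqrt\delta=1/(2k)$, Lemma \ref{lem:propagate} gives $|E|\le\eta_j$ for $z_j\in[1-\eps,1]$. For smaller $z_j$ we have $|E|\le\min(1,\eta_{j-1})\le\eta_j$. This proves \eqref{eq:induction}.

Finally $(1-\frac1{2k})^k\ge\frac12$, so
$$
|E(1,\dots,1)|\le\eta_k\le7^k\eta_0^{1/2}=3k\,7^kq^{1/6}\tau^{\gamma(1-\rho)/(200k^2)}.\eqno\square
$$

\section{Tribes have no better model}\label{sec:lower}

We turn to Theorem \ref{thm:lower}. A sparse tribes function is very close to a polynomial of degree $w$, whereas a bounded Gaussian function of small mean cannot be. We express this difference by a linear inequality involving only $O((1-\rho)w)$ derivatives of the stability at $\rho$. We then control those derivatives by the values on $[0,\rho]$.

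Let
$$
w=\left\lceil\frac{\log(1/\tau)}{\log(1/\alpha)}\right\rceil,\qquad M=8w,\qquad r=\cos\frac\pi{2M},\qquad J=\lceil2(1-\rho)w\rceil .
$$
We assume throughout that $w$ is sufficiently large in terms of $\rho$. In particular, $r>\rho$.

\subsection*{The function}

Take $N=\lfloor\alpha^{-w}/(40M)\rfloor$ disjoint blocks of $w$ coordinates. Let $S$ be the number of blocks all of whose coordinates equal the atom of mass $\alpha$, and let $f=\mathbf1\{S\ge1\}$. Every influence of $f$ is at most $\alpha^{w-1}\cdot\alpha(1-\alpha)\le\tau$.

Write $p=\EE f$. We have $\frac1{80M}\le\EE S\le\frac1{40M}$ and $\frac12\EE S\le p\le\EE S$, so
$$
\frac1{160M}\le p\le\frac1{40M}.
$$
The function $S$ has degree $w$, and $\EE(S-f)^2\le\EE S(S-1)\le(\EE S)^2\le4p^2$. Therefore
\begin{equation}\label{eq:tribes}
\|f^{\le w}\|_2^2\ge p-4p^2\ge p\left(1-\frac{0.1}M\right).
\end{equation}

\subsection*{A separating inequality}

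For a function $\varphi$ analytic in the unit disc, define
$$
\mathcal T(\varphi)=\sum_{j=0}^J\frac{\varphi^{(j)}(\rho)}{j!}(r-\rho)^j,\qquad
\Phi(\varphi)=\mathcal T(\varphi)-\left(\frac b{2p}+\frac1M\right)\varphi(0),
$$
where now $b=1-1/M$. Write $\varphi_g(z)=\Stab_z(g)$.

\begin{lemma}\label{lem:separate}
Every Gaussian function $F$ with values in $[0,1]$ satisfies
$$
\Phi(\varphi_f)-\Phi(\varphi_F)\ge\frac p{2M}.
$$
\end{lemma}

\begin{proof}
The binomial theorem gives
$$
\mathcal T(z^\ell)=r^\ell\,\PP\big(\mathrm{Bin}(\ell,1-\rho/r)\le J\big)\in[0,r^\ell].
$$
In particular $\mathcal T(\varphi_F)\le\Stab_r(F)$.

Let $a=\EE F$, and let $X,X'$ be independent standard Gaussian vectors. Put $X_j=X\cos\frac{j\pi}{2M}+X'\sin\frac{j\pi}{2M}$ for $0\le j\le M$. Consecutive vectors are $r$-correlated, while $X_0$ and $X_M$ are independent. For numbers $y_j\in[0,1]$, a union bound for independent Bernoulli variables shows that $y_0(1-y_M)\le\sum_{j<M}y_j(1-y_{j+1})$. Taking $y_j=F(X_j)$ and averaging, we get $a(1-a)\le M(a-\Stab_r(F))$. Hence
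$$
\mathcal T(\varphi_F)\le ba+\frac{a^2}M\le\frac{bp}2+\left(\frac b{2p}+\frac1M\right)a^2 .
$$
Since $\varphi_F(0)=a^2$, this says that $\Phi(\varphi_F)\le bp/2$.

Now let $\ell\le w$. Then $r^\ell\ge1-\frac w2(\frac\pi{2M})^2\ge1-0.16/M$. Also $1-\rho/r\le1-\rho$, so Markov's inequality applied to $2^{\mathrm{Bin}}$ gives
$$
\PP\big(\mathrm{Bin}(\ell,1-\rho/r)>J\big)\le2^{-J}e^{(1-\rho)w}\le(e/4)^{(1-\rho)w}\le\frac{0.1}M .
$$
Together with \eqref{eq:tribes}, this shows that $\mathcal T(\varphi_f)\ge p(1-0.36/M)$. As $\varphi_f(0)=p^2$,
$$
\Phi(\varphi_f)-\frac{bp}2\ge\frac{p(0.64-p)}M\ge\frac p{2M}.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Let $\varphi$ be a finite convex combination of functions $\varphi_F$. Put $\Delta=\varphi_f-\varphi$ and $\eta=\max_{[0,\rho]}|\Delta|\le1$. The function $\Delta$ is analytic and bounded by $2$ in the unit disc. By Lemma \ref{lem:separate} and linearity, $\Phi(\Delta)\ge p/(2M)$. In particular $\eta>0$.

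Substitute $z=(\zeta+\rho)/(1+\rho\zeta)$. As $\rho\ge\frac12$, the interval $[-\frac12,0]$ is mapped into $[0,\rho]$. If $|z-\rho|\le(1-\rho)/64$, then
$$
|\zeta|=\frac{|z-\rho|}{|1-\rho z|}\le\frac1{64},
$$
and Lemma \ref{lem:propagate} gives $|\Delta(z)|\le7\eta^{3/8}$. Since $0<r-\rho\le1-\rho$, Cauchy's estimates yield
$$
|\mathcal T(\Delta)|\le7\eta^{3/8}\sum_{j=0}^J64^j\le14\cdot64^J\eta^{3/8}.
$$
The coefficient of $\Delta(0)$ in $\Phi$ is at most $1/p\le160M$ in absolute value. We conclude that
$$
\frac1{320M^2}\le\Phi(\Delta)\le\big(14\cdot64^J+160M\big)\eta^{3/8}.
$$
Thus $\eta\ge cw^{-8}2^{-16J}$ for an absolute constant $c>0$. Because $32\log2<23$, for large $w$ we obtain
$$
\eta\ge e^{-23(1-\rho)w}\ge\tau^{24(1-\rho)/\log(1/\alpha)}=\tau^{768\gamma(1-\rho)}.
$$
This is a lower bound on the distance in $C[0,\rho]$ from $\varphi_f$ to the convex hull of the functions $\varphi_F$. The Hahn--Banach and Riesz representation theorems now provide the measure $\lambda$.
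\end{proof}

\section{Proofs of the auxiliary lemmas}\label{sec:aux}

\begin{proof}[Proof of Lemma \ref{lem:replace}]
Let $Y$ be a standard Gaussian vector in $\RR^q$, and for $s>0$ put $h_s(y)=\EE h(y+sY)$. Then $|h_s-h|\le s\sqrt q$. For a unit vector $v$, Gaussian integration by parts gives
$$
|\partial_v^3h_s(y)|=s^{-2}\left|\EE\big[\partial_vh(y+sY)\,(\langle Y,v\rangle^2-1)\big]\right|\le\sqrt2\,s^{-2}.
$$
Consider two consecutive hybrids, which differ only in the $i$-th argument. Write $R=A+D_iR$, where $A$ does not depend on that argument and $D_iR$ is linear in it. Expand $h_s(A+D_iR)$ to second order around $A$. These terms have the same expectation for both hybrids, because $Z_i$ and $Z_i'$ have the same first two moments and are independent of the other arguments. For the same reason, $\|D_iR(W)\|_2^2=t_i$ for every hybrid $W$. The two remainders contribute at most
$$
2\cdot\frac{\sqrt2}{6s^2}B^3t_i^{3/2}\le\frac{B^3t_i^{3/2}}{2s^2}.
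$$
With $\Sigma=\sum_it_i^{3/2}$, the total error is at most $2s\sqrt q+B^3\Sigma/(2s^2)$. Take $s=B\Sigma^{1/3}q^{-1/6}$, or let $s\to0$ if $\Sigma=0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:propagate}]
We may assume $\eta<1$. Let $D=\lceil\log_2(1/\eta)\rceil$, and let $Q$ be the Taylor polynomial of $\psi$ at $0$ of degree $D$. The Taylor coefficients are bounded by $2$, so $|\psi-Q|\le2\cdot2^{-D}\le2\eta$ on the disc of radius $\frac12$. Hence $|Q|\le3\eta$ on $[-\frac12,0]$.

By Bernstein's inequality, a polynomial of degree at most $D$ which is bounded by $1$ on $[-1,1]$ is bounded at any complex $y$ by $\max_\pm|y\pm\sqrt{y^2-1}|^D$. We apply this in the variable $y=1+4\zeta$. For $|\zeta|\le\delta\le\frac1{64}$,
$$
|y\pm\sqrt{y^2-1}|\le1+4\delta+\sqrt{4\delta(2+4\delta)}\le e^{3.4\sqrt\delta}.
$$
Since $D\le\log_2(1/\eta)+1$ and $3.4/\log2<5$,
$$
|\psi(\zeta)|\le2\eta+3\eta\,e^{3.4/8}\,\eta^{-5\sqrt\delta}\le7\eta^{1-5\sqrt\delta}.\qedhere
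$$
\end{proof}

\end{document}
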